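\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\E{\mathbb E}\def\bbP{\mathbb P}
\def\cX{\mathcal X}\def\cO{\mathcal O}
\def\e{\mathrm e}\def\d{\mathrm d}\def\dd{\;\!\d}\def\eps{\varepsilon}
\def\pl{\partial}\def\loc{\mathrm{loc}}\def\Lip{\mathop{\mathrm{Lip}}}
\newcommand{\QED}{\mbox{}\hfill\rule{5.6pt}{6pt}\medskip\par}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newenvironment{example}{\smallskip\noindent{\bf Example.}}{\smallskip}
\newenvironment{remark}{\smallskip\noindent{\bf Remark.}}{\smallskip}
\newenvironment{definition}{\smallskip\noindent{\bf Definition.}}{\smallskip}
\newenvironment{proof}{\noindent{\it Proof. }}{\QED}

\begin{document}
\title{Convergence to self-similar coarsening\\ in the parabolic sine-Gordon equation}
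\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the one-dimensional Allen-Cahn equation with a periodic
potential and random initial data on the whole line. We prove dynamic
scaling for the partial differential equation itself, with no mean-field
approximation and no assumption that the kinks are initially separated.
If the initial phase obeys a functional central limit theorem, typical
domains have length $(1+o(1))\log t$, while kinks of equal orientation
gather in blocks whose length is of order $(\log t)^2$. The pattern of
blocks converges in law to a universal self-similar state, which is the
image of Brownian motion under the collapsing sandpile flow. This flow is
the weak form of a deterministic coarsening model with nearest neighbor
interactions, and we show that the size distribution of that model also
approaches a self-similar profile. Data with long-range correlations lead
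to a one-parameter family of further limits.
\end{abstract}

\section{Introduction}

A system which is suddenly cooled below its ordering temperature breaks up
into domains of competing phases. The walls between these domains then
move and cancel each other, so that the pattern coarsens. According to the
dynamic scaling hypothesis, the statistics of the pattern become
independent of time once lengths are measured in a suitable growing unit,
and the limit does not depend on the details of the disordered initial
state. For deterministic equations this is hard to justify. All the
randomness lies in the data, and one has to follow infinitely many walls
through infinitely many generations of collisions.

The usual remedy is to simplify the dynamics. In the one-dimensional
Allen-Cahn equation with a double-well potential, the walls are kinks
which attract each other with exponentially small forces \cite{CaP89}.
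This leads to a model in which the shortest domain is repeatedly merged
with its neighbors \cite{NaK86,BDG94}. Gallay and Mielke \cite{GaM03}
solved the mean-field equation of that model and proved convergence to a
self-similar profile. Their work raises two general questions. Can such a
result be proved for a partial differential equation, rather than for a
reduced model? Can it be proved when neighboring domains interact, so
that the size distribution obeys no closed equation?

We answer both questions for an order parameter which is an angle. We
consider
\begin{equation}\label{eq:AC}
  \pl_t u=\pl_x^2u-W'(u),\qquad x\in\R,\quad t>0,
\end{equation}
where $W$ is smooth and $1$-periodic, $W(0)=0$, $W''(0)=1$, and $W>0$ on
$(0,1)$. The main example is $W(u)=(1-\cos2\pi u)/4\pi^2$, the parabolic
sine-Gordon equation. It describes a planar ferromagnet with an easy
axis, $\pi u$ being the angle between the magnetization and the axis. If
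the initial angles at distant points are independent, the continuous
phase $u_0=u(0,\cdot)$ behaves like a random walk.

The following heuristic picture explains our results. A kink joins two
consecutive integers, and is either ascending or descending. Kinks of
opposite orientation attract and annihilate. Kinks of the same
orientation repel, and at time $t$ they have been pushed a distance
$\log t$ apart. An interval of length $\lambda$ initially contains an
excess of about $\sqrt\lambda$ kinks of one orientation. These cannot
cancel among themselves, and they fill the interval when
$\sqrt\lambda\,\log t\approx\lambda$. We therefore expect blocks of
equally oriented kinks, of length about $(\log t)^2$, and we look at
\[
  u^\ell(s,x)=\ell^{-1}u(\e^{s\ell},\ell^2x),\qquad \ell\gg1 .
\]
In these variables a block is a segment of slope $\pm1/s$. Since the
repulsion preserves its center of mass, the segment turns about its
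midpoint as $s$ grows. If $x_j$ are the corners of the resulting zigzag
and $L_j=x_j-x_{j-1}$, this means that
\begin{equation}\label{eq:model}
  s\,\frac{\d x_j}{\d s}=\frac{L_j-L_{j+1}}4,\qquad\text{hence}\qquad
  s\,\frac{\d L_j}{\d s}=\frac{2L_j-L_{j-1}-L_{j+1}}4 .
\end{equation}
When an interval shrinks to a point, its two neighbors merge. Thus
(\ref{eq:model}) is again a coarsening model for partitions of the line,
but now neighboring lengths are coupled at all times. In terms of the
height $h(s,x)$ of the zigzag, it takes the form
\begin{equation}\label{eq:sand}
  \pl_sh=\pl_x\sigma,\qquad |\pl_xh|\le\frac1s,\qquad
  \sigma\,\pl_xh=\frac{|\sigma|}s ,
\end{equation}
where the flux $\sigma$ is a Lagrange multiplier. Although
(\ref{eq:model}) is a backward heat equation, system (\ref{eq:sand})
obeys a comparison principle, and it makes sense for very rough data at
$s=0$. These two facts take the place of an explicit solution formula.

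In Sections~\ref{s:lim} and \ref{s:cauchy} we study (\ref{eq:sand}) on
the whole line. We show in particular that it has almost surely a unique
solution $h$ when $h(0,\cdot)$ is a Brownian motion. In
Section~\ref{s:self} we prove that this solution is self-similar in law,
and that at each time $s>0$ segments of slope $\pm1/s$ cover almost all
of the line.

Section~\ref{s:conv} contains our main result, Theorem~\ref{thm:main}.
Assume that $\lambda^{-1/2}u_0(\lambda\,\cdot)$ converges in law to a
Brownian motion as $\lambda\to\infty$, in a weighted uniform norm, and let
$h$ be the corresponding solution of (\ref{eq:sand}). Then the solution
of (\ref{eq:AC}) satisfies
\[
  \frac{u\bigl(t,(\log t)^2\,\cdot\,\bigr)}{\log t}\ \longrightarrow\
  h(1,\cdot)\qquad\text{in law, as }t\to\infty .
\]
The orientation of the kinks converges on the same scale to
$\pl_xh(1,\cdot)=\pm1$. Moreover, all but a vanishing fraction of the
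space is covered by domains of length $(1+o(1))\log t$. So there are two
diverging lengths. On the smaller one the domain size distribution tends
to a Dirac mass, and on the larger one the pattern has a random limit
which depends on the law of $u_0$ only through one variance. If $u_0$ is
attracted by a fractional Brownian motion of index $H\in(0,1)$, the same
holds with blocks of length $(\log t)^{1/(1-H)}$. Finally,
Theorem~\ref{thm:model} shows that the size distribution of the interval
model (\ref{eq:model}) converges to a self-similar profile.

Let us now compare with earlier work. The mean-field theory of
\cite{GaM03} was completed in \cite{MNP10}. Its conclusions hold for
spatial coalescence processes that preserve the independence of the
lengths \cite{FRT14}. For the Allen-Cahn equation, the motion and
annihilation of kinks are analyzed in \cite{CaP89,Ch04} on a bounded
interval, in \cite{EcR98} for well separated kinks on the line, and in
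\cite{BOS11} for multiple wells and finite energy. Equation (\ref{eq:AC})
is homogenized on the diffusive time scale in \cite{Je97,ABM11}. There
the macroscopic slope is of order one, whereas ours tends to zero and
time is exponentially long. For deterministic interval models with local
interactions we refer to \cite{HNV16,LaP17}. In particular, Lazar and
Pemantle \cite{LaP17} consider the velocities (\ref{eq:model}) with a
different rule, in which a vanishing interval is deleted and its
neighbors stay distinct. They find a self-similar state and conjecture
that it is universal. Theorem~\ref{thm:model} proves universality for the
two-phase rule, and says nothing about theirs. We know of no earlier
scaling limit for (\ref{eq:AC}) or (\ref{eq:model}) with disordered data.

Several ingredients are borrowed. System (\ref{eq:sand}) is the collapsing
sandpile of Evans, Feldman and Gariepy \cite{EFG97}, written with a
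multiplier as in \cite{Pr96}. That a conserved charge can control
coarsening through its initial fluctuations is known from two-species
annihilation \cite{ToW83,BrL91}, and the role of winding in producing two
length scales was pointed out for the isotropic XY chain in \cite{RuB95}.
Deducing convergence from comparison and consistency is the strategy of
\cite{BaS91}, and our gradient bound is a parabolic relative of Modica's
inequality \cite{Mo85}.

Our method relies on the conserved winding number, so it does not apply
to the real-valued double-well equation. We also obtain no formula for
the limiting law, and we do not exclude that the corners of $h(1,\cdot)$
accumulate on a null set.

\section{The limiting equation and its facets}\label{s:lim}

Let $\cX$ be the separable Banach space of continuous functions
$X:\R\to\R$ with $X(x)=o(|x|)$ as $|x|\to\infty$, equipped with the norm
$\sup_x|X(x)|/(1+|x|)$. For $X\in\cX$ and $s>0$ we set
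\[
  X^+_s(x)=\sup_{y\in\R}\Bigl(X(y)-\frac{|x-y|}{2s}\Bigr),\qquad
  X^-_s=-(-X)^+_s ,
\]
and $D_s=\max\{X^+_s-X,\,X-X^-_s\}$. The envelopes $X^\pm_s$ lie in $\cX$
and have Lipschitz constant at most $1/(2s)$. They are monotone in $s$,
and converge to $X$ locally uniformly as $s\to0$. If $X_n\to X$ in $\cX$,
the envelopes of $X_n$ converge to those of $X$ locally uniformly, and
they are $o(|x|)$ uniformly in $n$.

\begin{definition}
A {\it solution} of (\ref{eq:sand}) on $[0,S]$ with data $X\in\cX$ is a
continuous function $h:[0,S]\times\R\to\R$, locally Lipschitz for $s>0$,
such that $h(0)=X$, $\sup_s|h(s,x)|=o(|x|)$, and (\ref{eq:sand}) holds
for some $\sigma\in L^\infty_\loc((0,S]\times\R)$. The first relation is
understood in the sense of distributions, and the other two almost
everywhere.
\end{definition}

Since $\pl_x\sigma=\pl_sh$, we may assume that $\sigma(s,\cdot)$ is
locally Lipschitz for almost every $s$. The set of solutions is invariant
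under translations in $x$, addition of constants, change of sign, and the
scalings
\begin{equation}\label{eq:scaling}
  h(s,x)\ \mapsto\ b^{-1}h(\nu s,\nu bx),\qquad \nu,b>0 .
\end{equation}

\begin{lemma}\label{lem:comp}
Let $J$ be a compact interval. Let $h,\tilde h$ be continuous on
$[0,S]\times J$, locally Lipschitz for $s>0$, and satisfy
{\rm(\ref{eq:sand})}. If $h\le\tilde h$ for $s=0$ and for $x\in\pl J$,
then $h\le\tilde h$ on $[0,S]\times J$. In particular, any solution with
data $X$ satisfies
\begin{equation}\label{eq:env}
  X^-_s\le h(s)\le X^+_s .
\end{equation}
\end{lemma}

\begin{proof}
We have $\sigma\pl_xh=|\sigma|/s\ge\sigma\pl_x\tilde h$, and the same with
the roles exchanged. Hence, for almost every $s$,
\[
  \frac12\frac{\d}{\d s}\int_J(h-\tilde h)_+^2\dd x
  =-\int_{J\cap\{h>\tilde h\}}(\sigma-\tilde\sigma)(\pl_xh-\pl_x\tilde h)
  \dd x\le0 .
\]
For (\ref{eq:env}), fix $s_1$ and $x_1$. The cone
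$X^+_{s_1}(x_1)+|x-x_1|/(2s_1)$ satisfies (\ref{eq:sand}) on $[0,s_1]$
with zero flux. It lies above $X$, and above $h$ for large $|x|$. Thus
$h(s_1,x_1)\le X^+_{s_1}(x_1)$. The lower bound is symmetric.
\end{proof}

A {\it facet} of $h(s)$ is a maximal nonempty open interval on which
$h(s)$ is affine with slope $1/s$ or $-1/s$. We write $L(s,x)$ for the
length of the facet containing $x$, and set $L(s,x)=0$ if there is none.
The next lemma says that facets turn about their midpoints, and that
nothing else moves.

\begin{lemma}\label{lem:facet}
Let $h$ be a solution with data $X$. Then $L(s,x)\le8sD_s(x)$. For almost
every $s$, the flux vanishes outside the facets, and on a facet
$(\alpha,\beta)$ of slope $\pm1/s$ it is given by
\begin{equation}\label{eq:flux}
  \sigma(s,x)=\pm\frac{(x-\alpha)(\beta-x)}{2s^2}.
\end{equation}
Moreover, $|\sigma|\le8D_s^2$ and $|\pl_sh|\le4D_s/s$ almost everywhere.
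\end{lemma}

\begin{proof}
By (\ref{eq:env}), $|h(s,y)-X(x)|\le D_s(x)+|y-x|/(2s)$ for all $x,y$. If
$x,y$ lie in one facet, this gives $|y-x|/s\le2D_s(x)+|y-x|/(2s)$, that
is, $|y-x|\le4sD_s(x)$. This bounds $L$, and the last two estimates will
follow from (\ref{eq:flux}).

For almost every $s$, the function $\sigma(s,\cdot)$ is continuous, and
for almost every $x$ the derivative $\pl_sh(s,x)$ exists and
(\ref{eq:sand}) holds. Fix such an $s$. A point where $\sigma\ne0$ lies
in a facet, by continuity and the last relation in (\ref{eq:sand}). Thus
$\sigma$ vanishes outside the facets, in particular at their endpoints.
If $x<y$ lie in a facet of slope $1/s$, the function
$s'\mapsto h(s',y)-h(s',x)-(y-x)/s'$ is maximal at $s'=s$. Therefore
$\pl_x\sigma(s,y)-\pl_x\sigma(s,x)=-(y-x)/s^2$ for almost all such $x,y$,
which gives (\ref{eq:flux}). Descending facets are treated in the same
way.
\end{proof}

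\begin{lemma}\label{lem:compact}
Let $h_n$ be solutions on $[0,S]$ whose data converge to $X$ in $\cX$.
Then a subsequence converges locally uniformly to a solution $h$ with
data $X$. Along any such subsequence:\\
{\bf a)} for every $s>0$, $\limsup L_n(s,x)\le L(s,x)$ for almost every
$x$;\\
{\bf b)} $L_n\to L$ locally in measure on $(0,S)\times\R$.
\end{lemma}

\begin{proof}
Equicontinuity follows from Lemma~\ref{lem:facet} for $s>0$, and from
(\ref{eq:env}) at $s=0$. The limit inherits (\ref{eq:env}), so it has the
required growth. The fluxes are locally bounded, and we may assume that
$\sigma_n$ and $|\sigma_n|$ converge weakly, with
$\sigma_n\rightharpoonup\sigma$. In the sense of distributions,
\[
  \frac{|\sigma_n|}s=\sigma_n\pl_xh_n
  =\pl_x(\sigma_nh_n)-\tfrac12\pl_s(h_n^2)\ \longrightarrow\ \sigma\pl_xh .
\]
Hence $\sigma\pl_xh\ge|\sigma|/s$. The opposite inequality holds because
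$|\pl_xh|\le1/s$, so $h$ is a solution.

Fix $s$, and a point $x$ which is not an endpoint of a facet of $h(s)$.
A nondegenerate limit of facets of $h_n(s)$ lies in the closure of a
facet of $h(s)$. So the distances from $x$ to the left and right ends of
its facet for $h_n(s)$ have upper limits no larger than the corresponding
distances for $h(s)$. This proves a). By (\ref{eq:flux}) it also gives
$\limsup|\sigma_n|\le|\sigma|$ almost everywhere. Together with weak lower
semicontinuity, this implies $|\sigma_n|\to|\sigma|$ in $L^1_\loc$. Since
$2s^2|\sigma_n|$ is the product of the two distances, each of them
converges locally in measure. This proves b).
\end{proof}

The following finite solutions will serve as barriers.

\begin{example}
Let $s_0>0$, $M\in\R$ and $x_0<\dots<x_{2m}$. Let $Y(s_0)$ be a continuous
function which equals $M$ outside $(x_0,x_{2m})$, is less than $M$
inside, and has slope $(-1)^j/s_0$ on $(x_{j-1},x_j)$. The corners with
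odd index are {\it valleys}, and the interior corners with even index are
{\it peaks}. We set $Y(s)=Y(s_0)$ for $s\le s_0$. For $s\ge s_0$, we move
the interior corners by (\ref{eq:model}), and the outer ones by
$s\dot x_0=-L_1/2$ and $s\dot x_{2m}=L_{2m}/2$. The heights $y_j$ of the
corners evolve by
\[
  s\dot y_j=\tfrac14(y_{j-1}-2y_j+y_{j+1})\quad(0<j<2m),\qquad
  y_0=y_{2m}=M ,
\]
and $Y(s)$ is defined by linear interpolation. A direct calculation shows
that the relations $y_j-y_{j-1}=(-1)^jL_j/s$ are preserved, and that
$\pl_sY=\pl_x\sigma$ with $\sigma$ as in (\ref{eq:flux}). The interior
heights stay below $M$ by the maximum principle, so the two outer facets
never vanish. When other facets vanish, $Y(s)$ is a function of the same
type with fewer corners, and we restart from it. This happens finitely
many times, and yields a Lipschitz solution on any $[0,S]$. We call it a
{\it cup} with initial time $s_0$.
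\end{example}

\section{The Cauchy problem for the limiting equation}\label{s:cauchy}

We first approximate arbitrary data from above by cups.

\begin{lemma}\label{lem:cups}
Let $X\in\cX$, $S>0$ and $J_n=[-2n,2n]$. There are cups $Y_n$, with
initial times $s_n\to0$ and outer corners initially at $\pm(n+1)$, such
that $Y_n(0)\to X$ in $\cX$ and, for large $n$,
\begin{equation}\label{eq:admis}
  Y_n(0)>X^+_{s_n}\quad\text{on }J_n,\qquad
  (Y_n(0))^-_S>X^+_S\quad\text{on }\pl J_n .
\end{equation}
\end{lemma}

\begin{proof}
Let $M_n=2+\max_{J_n}X_S^+$, so that $M_n=o(n)$. Choose
$s'\le\min\{S,1/n\}$ with $X^+_{s'}\le X+1/n$ on $J_n$. Let $f$ be a
Lipschitz function which equals $X^+_{s'}+1/n$ on $[-n,n]$, equals $M_n$
for $|x|\ge n+1$, and satisfies $X^+_{s'}+1/n\le f<M_n$ in between. We
interpolate $f$ on a fine subdivision of $[-n-1,n+1]$ by V-shaped pieces
with slopes $\pm1/s_n$, where $s_n\le s'$ and $1/s_n>\Lip f$. This gives
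a cup with $|Y_n(0)-f|\le1/(2n)$. The convergence in $\cX$ and the first
inequality are clear. For large $n$,
\[
  (Y_n(0))^-_S(\pm2n)\ge\min\Bigl\{M_n,\ \min_{J_n}X+\frac{n-1}{2S}\Bigr\}
  =M_n ,
\]
which gives the second one.
\end{proof}

A random element $X$ of $\cX$ has {\it stationary increments} if the law
of $X(x+\cdot)-X(x)$ does not depend on $x$.

\begin{theorem}\label{thm:cauchy}
Let $S>0$.\\
{\bf a)} For every $X\in\cX$ there are a largest solution $h^+$ and a
smallest solution $h^-$ on $[0,S]$ with data $X$. The cups of
Lemma~\ref{lem:cups} converge to $h^+$ locally uniformly.\\
{\bf b)} If $X$ is a random element of $\cX$ with stationary increments,
then $h^+=h^-$ almost surely.
\end{theorem}

\begin{proof}
By (\ref{eq:admis}) and Lemma~\ref{lem:comp}, every solution with data
$X$ lies below $Y_n$ on $[0,S]\times J_n$. By Lemma~\ref{lem:compact},
the sequence $Y_n$ is precompact and its limit points are solutions with
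data $X$. Each of them is therefore the largest solution. We obtain $h^-$
by changing signs, and a) follows. For fixed $n$, the inequalities
(\ref{eq:admis}) persist when $X$ is slightly perturbed in $\cX$. Hence
$h^+(s,x)$ is an upper semicontinuous, and thus measurable, function of
$X$.

To prove b), fix $s\in(0,S]$ and let $g=h^+(s)-h^-(s)\ge0$. The extremal
solutions commute with translations and with the addition of constants.
So $g$ is a stationary process, and so is $D_S$. Integrating the
conservation law in (\ref{eq:sand}) and using Lemma~\ref{lem:facet}, we
find
\[
  \int_0^Rg(x)\dd x\le16S\bigl(D_S(0)^2+D_S(R)^2\bigr).
\]
The right-hand side is tight as $R\to\infty$, so $\int_0^\infty g<\infty$
almost surely. Thus $\int_R^{R+1}g\to0$ almost surely. Since the law of
this integral does not depend on $R$, it vanishes almost surely for each
$R\in\R$. We conclude by continuity in $s$ and $x$.
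\end{proof}

If $h^+=h^-$ for all integers $S$, we write $h^X$ for the resulting
solution on $[0,\infty)$. By Lemma~\ref{lem:compact}, any solutions whose
data converge to $X$ in $\cX$ then converge to $h^X$.

\section{Properties of the self-similar states}\label{s:self}

Our limits will be the solutions $h^X$ with data of the following type.

\medskip\noindent
{\bf (H)} {\it $X$ is a random element of $\cX$ with stationary
increments, and $X(1)\ne0$ almost surely. For some $H\in(0,1)$ and all
$\lambda>0$, the process $\lambda^{-H}X(\lambda\,\cdot)$ has the same law
as $X$.}

\medskip\noindent
We set $\gamma=1/(1-H)$. Two-sided Brownian motion satisfies (H) with
$H=1/2$ and $\gamma=2$. Fractional Brownian motion provides an example
for every $H$.

A uniform limit of zigzags need not have any facet, so we must show that
very short facets do not take up a positive fraction of the line. The
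following lemma says that this fraction cannot increase with time.

\begin{lemma}\label{lem:mono}
Let $X\in\cX$ and $S>0$, and let $L$ be the facet length of $h^+$. There
is $R_0=R_0(X,S)$ such that the following holds for almost every
$s_1\in(0,S)$. For all $s_2\in(s_1,S]$, $\mu>0$, $R\ge R_0$, and all
Lipschitz functions $\psi\ge0$ supported in $[-R,R]$,
\begin{equation}\label{eq:mono}
  \int\frac{\mu\,\psi(x)}{\mu+L(s_2,x)}\dd x\le
  \int\frac{\mu\,\psi(x)}{\mu+L(s_1,x)}\dd x
  +C\mu R\Lip\psi\,\Bigl(1+\log\frac{s_2}{s_1}\Bigr),
\end{equation}
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
We first treat the cups $Y_n$ of Lemma~\ref{lem:cups}, with $s_n<s_1$. By
Lemma~\ref{lem:facet}, their facets have length $o(|x|)$ uniformly in
$n$. So if $R\ge R_0$ and $n$ is large, the facets meeting $[-R,R]$ and
their neighbors are contained in $[-2R,2R]$, and none of them is an outer
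facet.

Let $\psi_j$ be the minimum of $\psi$ on $[x_{j-1},x_j]$, and define
\[
  F(s)=\sum_j\psi_j\,\varphi(L_j),\qquad
  \varphi(L)=\frac{\mu L}{\mu+L}.
\]
This sum differs from $\int\mu\psi/(\mu+L)\dd x$ by at most
$2\mu R\Lip\psi$. It does not increase when facets merge, because
$\varphi$ is subadditive. Between mergers, (\ref{eq:model}) and a
summation by parts give, for almost every $s$,
\[
  s\dot F=\sum_js\dot\psi_j\,\varphi(L_j)+\frac14\sum_j
  \bigl(\psi_j\varphi'(L_j)-\psi_{j+1}\varphi'(L_{j+1})\bigr)(L_j-L_{j+1}).
\]
In the first sum we use $\varphi\le\mu$ and
$s|\dot\psi_j|\le(L_{j-1}+L_j+L_{j+1})\Lip\psi$. In the second, assume for
instance that $L_j\le L_{j+1}$. Since $\varphi'$ is decreasing, the term
of index $j$ is at most
\[
  |\psi_j-\psi_{j+1}|\,\varphi'(L_{j+1})L_{j+1}\le
  \mu(L_j+L_{j+1})\Lip\psi .
\]
Only facets inside $[-2R,2R]$ contribute, so $s\dot F\le C\mu R\Lip\psi$.
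This proves (\ref{eq:mono}) for $Y_n$.

By Lemma~\ref{lem:compact}~b) we can extract a subsequence along which,
for almost every $s_1$, the lengths at time $s_1$ converge almost
everywhere. We pass to the limit using dominated convergence on the
right, and Lemma~\ref{lem:compact}~a) with Fatou's lemma on the left.
\end{proof}

\begin{theorem}\label{thm:self} {\rm (Self-similar states)}\\
Assume {\rm(H)} and let $h=h^X$.\\
{\bf a)} For each $\nu>0$, the function
$\nu^{1-\gamma}h(\nu s,\nu^\gamma x)$ has the same law as $h$.\\
{\bf b)} Almost surely, for every $s>0$, the facets of $h(s)$ cover
almost all of $\R$.\\
{\bf c)} For all $s>0$ and $x\in\R$, the length $L(s,x)$ has the law of
$s^\gamma L^*$, where $L^*=L(1,0)$ is almost surely positive and finite.
For standard Brownian motion, $\bbP(L^*>r)\le4\e^{-r/8}$.
\end{theorem}

\begin{proof}
Assertion a) follows from uniqueness and (\ref{eq:scaling}) with
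$b=\nu^{\gamma-1}$.

To prove b), let $Z(s)=\{x\,|\,L(s,x)=0\}$ and fix $s_2$. Letting
$\mu\to0$ in (\ref{eq:mono}), we see that $Z(s_2)\setminus Z(s_1)$ is a
null set for almost every $s_1<s_2$. For almost every $s_1$ the flux
vanishes on $Z(s_1)$, so $\pl_sh=\pl_x\sigma=0$ almost everywhere on that
set. Integrating in time, we obtain $h(s_2,x)=X(x)$ for almost every
$x\in Z(s_2)$.

It thus suffices to show that, almost surely, $X$ does not coincide with
any Lipschitz function on a set of positive measure. For integers
$K,n\ge1$, let $\rho_{K,n}(x)$ be the proportion of $y\in(0,1/n)$ for
which $|X(x+y)-X(x)|\le Ky$. By (H),
\[
  \E\rho_{K,n}(x)\le\bbP\bigl(|X(1)|\le Kn^{H-1}\bigr)\to0
  \quad\text{as }n\to\infty .
\]
By the theorems of Fatou and Fubini, almost surely
$\liminf_n\rho_{K,n}(x)=0$ for all $K$ and almost all $x$. On the other
hand, $\rho_{K,n}(x)\to1$ at each density point of a set on which $X$ is
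$K$-Lipschitz. This proves b).

The first part of c) follows from a), b) and the stationarity of
$L(s,\cdot)$. Finally $L^*\le8D_1(0)$ by Lemma~\ref{lem:facet}. In the
Brownian case, $D_1(0)=\sup_y(|X(y)|-|y|/2)$ is the maximum of four
exponential variables of mean one.
\end{proof}

\section{Global convergence results}\label{s:conv}

We now return to equation (\ref{eq:AC}). Since $W'$ and $W''$ are
bounded, it is globally well posed for data in $\cX$, and the comparison
principle holds for functions of at most linear growth. Adding an integer
to a supersolution gives a supersolution. Changing $u$ into $-u$ gives an
equation of the same type, so each upper bound below has a symmetric
lower bound.

Throughout this section $\gamma>1$ is fixed and $\ell\to\infty$. We set
$a=\ell^{\gamma-1}$ and write, for any function $u(t,x)$,
\[
  u^\ell(s,x)=a^{-1}u(\e^{s\ell},a\ell x).
\]

We need two families of barriers, which are constructed in
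Appendix~\ref{app:A}. The first one yields an analog of (\ref{eq:env}).
It requires no preparation of the data, and it will allow us to skip the
stage in which kinks are formed.

\begin{lemma}\label{lem:cone}
Let $0<\theta<1$. If $T$ is large enough, depending only on $\theta$ and
$W$, then every solution of {\rm(\ref{eq:AC})} satisfies, for
$0\le t_1\le t\le T$,
\[
  u(t,x)\le\sup_{y\in\R}\Bigl(u(t_1,y)-\frac{\theta|x-y|}{\log T}\Bigr)+4 .
\]
\end{lemma}

The second barrier is a single block of kinks, which turns about a point
lying above its middle.

\begin{lemma}\label{lem:ramp}
Let $0<s_1<s_2$, $x_c\in\R$, and $y_-<y_c<y_+$ with $y_-+y_+<2y_c$. For
large $\ell$ there is a supersolution $U$ of {\rm(\ref{eq:AC})} on a
region $\e^{s_1\ell}\le t\le\e^{s_2\ell}$, $x\le\xi_+(t)$, with the
following properties. The function $U(t,\cdot)$ equals
$\lfloor ay_-\rfloor+\e^{-s_2\ell}$ for $x\le\xi_-(t)$, and then increases
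to the value $ay_+$ at $\xi_+(t)$. Uniformly as $\ell\to\infty$,
\[
  \frac{\xi_\pm(\e^{s\ell})}{a\ell}\to x_c+s(y_\pm-y_c),\qquad
  U^\ell(s,x)-\max\Bigl\{y_-,\ y_c+\frac{x-x_c}s\Bigr\}\to0 .
\]
\end{lemma}

We call $U$, and also its reflection in $x$, a {\it ramp}. By joining
ramps we can follow any cup.

\begin{proposition}\label{prop:cup}
Let $Y$ be a cup with initial time $s_0<S$. Let $v=v_\ell$ solve
{\rm(\ref{eq:AC})} for $t\ge\e^{s_0\ell}$, with $v^\ell(s_0)=Y(s_0)$. Then
\[
  \limsup_{\ell\to\infty}\ \sup_{[s_0,S]\times\R}\,(v^\ell-Y)\le0 .
\]
\end{proposition}

\begin{proof}
Let $e(s)=\limsup_\ell\sup_x(v^\ell(s,x)-Y(s,x))$. This quantity is
finite, and $e(s_0)=0$. Let $\omega$ be the oscillation of $Y$. For
$0<\kappa<1/s$ we have
\[
  Y(s,y)-\kappa|x-y|\le Y(s,x)+(1-\kappa s)\,\omega .
\]
We apply Lemma~\ref{lem:cone} with $T=\e^{(s+\Delta)\ell}$, which
corresponds to $\kappa=\theta/(s+\Delta)$, and we let $\theta\to1$. Since
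$Y$ is Lipschitz in $s$, we obtain
\begin{equation}\label{eq:crude}
  \limsup_{\ell\to\infty}\sup_{[s,s+\Delta]\times\R}(v^\ell-Y)\le
  e(s)+C\Delta ,
\end{equation}
with $C$ independent of $s$ and $\Delta$.

Next, fix $s\in[s_0,S)$ and $\eta>0$. We claim that, for all small
$\Delta>0$,
\begin{equation}\label{eq:fine}
  e(s+\Delta)\le e(s)+2\eta\Delta/s .
\end{equation}
For small $\Delta$, no facet of $Y(s)$ vanishes during $[s,s+\Delta]$.
Let $P_j(s',\cdot)$ be the affine function which agrees with $Y(s')$ on
its facet of index $j$. Let $(x_c,y_c)$ be the point on the graph of
$P_j(s,\cdot)$ at height
\[
  y_c=\tfrac12\bigl(y_{j-1}(s)+y_j(s)\bigr)+\eta ,
\]
and set $\Lambda_j(s',x)=y_c+(-1)^j(x-x_c)/s'$. Since $P_j$ turns about
the midpoint of its facet, we have on bounded sets
\begin{equation}\label{eq:lines}
  \Lambda_j(s',x)=P_j(s',x)+\frac{\eta(s'-s)}s+\cO(\Delta^2),\qquad
  s\le s'\le s+\Delta .
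\end{equation}

For each valley $x_j$, define $b_j=y_j(s+\Delta)+2\eta\Delta/s$. Valleys
rise with time. So if $\Delta$ is small, (\ref{eq:lines}) shows that
$\Lambda_j$ and $\Lambda_{j+1}$ cross strictly below the level $b_j$
throughout $[s,s+\Delta]$, and we also have $b_j<y_j(s)+\eta$. At a peak
$x_j$, the two lines cross strictly below $y_j(s)+\eta$ and strictly
above $b_{j\pm1}$.

To each facet we associate the ramp which follows $\Lambda_j$ on
$[s,s+\Delta]$. For $y_-$ we take the level $b$ of the adjacent valley,
and for $y_+$ the upper height of the facet at time $s$, plus $\eta$.
Then $y_-+y_+<2y_c$, so Lemma~\ref{lem:ramp} applies. For large $\ell$,
these ramps fit together as follows. Near a valley, the two ramps are
equal to the same constant on an interval, and we join them there. Near a
peak, they cross before reaching their upper ends, and we take their
minimum. At the two outer corners, we take the minimum with the constant
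solution $\lceil aM\rceil$, where $M$ is the top level of the cup.

The result is a supersolution $U$ on the whole line. The functions
$U^\ell$ converge uniformly to the zigzag formed by the lines
$\Lambda_j$, with its valleys filled up to the levels $b_j$ and its ends
cut at the level $M$. This limit lies above $Y(s)$ at time $s$. By
(\ref{eq:lines}), it lies below $Y(s+\Delta)+2\eta\Delta/s$ at time
$s+\Delta$. For any $\eps>0$ and large $\ell$, we can thus compare $v$
with $U+\lceil a(e(s)+\eps)\rceil$. This proves (\ref{eq:fine}).

Now fix $\eps>0$, and consider the set of $s$ such that
$e(s')\le\eps(s'-s_0)$ for all $s'\in[s_0,s]$. It is a closed interval by
(\ref{eq:crude}), and by (\ref{eq:fine}) it cannot end before $S$. Hence
$e\le0$. Applying (\ref{eq:crude}) on a fine subdivision of $[s_0,S]$
completes the proof.
\end{proof}

To describe the individual domains we need one more estimate, which is
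proved in Appendix~\ref{app:B}.

\begin{lemma}\label{lem:grad}
Let $u=u_\ell$ be solutions of {\rm(\ref{eq:AC})} such that
$a^{-1}u(0,a\ell\,\cdot)$ converges in $\cX$. For every $R>0$,
\[
  \tfrac12|\pl_xu|^2-W(u)\le\e^{-\ell+o(\ell)}\qquad
  \text{for }t=\e^\ell,\quad|x|\le Ra\ell .
\]
\end{lemma}

A {\it domain} at time $t$ is a connected component of the set where
$\mathrm{dist}(u(t,x),\Z)<1/4$. Its {\it orientation} is $+1$ if it is
bounded and $u$ increases by $1/2$ from its left to its right endpoint.
It is $-1$ if $u$ decreases by $1/2$, and $0$ in all other cases. We
denote by $d(t,x)$ and $\chi(t,x)$ the length and the orientation of the
domain containing $x$. Both are zero if there is no such domain.

\begin{theorem}\label{thm:main} {\rm (Dynamic scaling for (\ref{eq:AC}))}\\
Let $X$ satisfy {\rm(H)}, and let $\gamma=1/(1-H)$. Let $u_0$ be a random
element of $\cX$ such that $\lambda^{-H}u_0(\lambda\,\cdot)\to X$ in law
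in $\cX$ as $\lambda\to\infty$. Then the solution of {\rm(\ref{eq:AC})}
with data $u_0$ has the following properties as $\ell\to\infty$.\\
{\bf a)} For the topology of locally uniform convergence on
$(0,\infty)\times\R$,
\[
  \ell^{1-\gamma}u(\e^{s\ell},\ell^\gamma x)\ \longrightarrow\ h^X(s,x)
  \qquad\text{in law.}
\]
{\bf b)} Jointly with {\rm a)},
$\chi(\e^\ell,\ell^\gamma\,\cdot)\to\pl_xh^X(1,\cdot)$ in law in
$L^1_\loc(\R)$.\\
{\bf c)} For all $R,\eps>0$, the measure of the set
\[
  \bigl\{x\in[-R,R]\ \big|\ |d(\e^\ell,\ell^\gamma x)-\ell|>\eps\ell\bigr\}
\]
tends to zero in probability. If $\e^{2\pi\mathrm iu_0}$ is a stationary
process, then $d(t,0)/\log t\to1$ in probability.
\end{theorem}

\begin{proof}
Since $(a\ell)^H=a$, the data $X_\ell=a^{-1}u_0(a\ell\,\cdot)$ converge in
law to $X$. We fix a sequence $\ell\to\infty$. By Skorokhod's
representation theorem we may assume that $X_\ell\to X$ in $\cX$ almost
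surely, the solution $u$ now depending on $\ell$. We fix a realization
for which the conclusions of Theorems~\ref{thm:cauchy}~b) and
\ref{thm:self}~b) hold. The rest of the argument is deterministic.

Fix $S>0$, and a cup $Y_n$ satisfying (\ref{eq:admis}). Let $v$ be the
corresponding solution of Proposition~\ref{prop:cup}. By
Lemma~\ref{lem:cone} with $\theta=1/2$, we have for $s_n\le s\le S$
\[
  u^\ell(s)\le(X_\ell)^+_s+4/a,\qquad v^\ell(s)\ge(Y_n(0))^-_S-4/a .
\]
In view of (\ref{eq:admis}), it follows that $u^\ell\le v^\ell$ on the
parabolic boundary of $[s_n,S]\times J_n$ for large $\ell$. By
comparison, this holds in the whole rectangle, and
Proposition~\ref{prop:cup} gives $u^\ell\le Y_n+o(1)$ there. Since
$Y_n\to h^X$, we obtain $u^\ell\le h^X+o(1)$ locally uniformly. The lower
bound is symmetric, and a) is proved.

Let $I$ be a compact interval inside a facet of $h^X(1)$, say of slope
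$+1$. By a), the function $u(\e^\ell,\cdot)$ increases by $(1+o(1))a|I|$
across $a\ell I$. This interval therefore contains at least
$(1-o(1))a|I|$ domains of orientation $+1$. Indeed, for each intermediate
integer $j$, one such domain starts at the last point where $u=j-1/4$. By
Lemma~\ref{lem:grad} and (\ref{eq:int}) below, each of them has length at
least
\[
  \int_{-1/4}^{1/4}\frac{\d w}{\sqrt{2W(w)+2\e^{-\ell+o(\ell)}}}
  =(1-o(1))\,\ell .
\]
The total length available is only $a\ell|I|$. So these domains cover
$a\ell I$ up to a set of measure $o(a\ell)$, and those longer than
$(1+\eps)\ell$ have total length $o(a\ell)$. Since the facets cover almost
all of $\R$, this proves b) and the first part of c). If
$\e^{2\pi\mathrm iu_0}$ is stationary, the law of $d(t,x)$ does not depend
on $x$, which gives the last assertion.
\end{proof}

\begin{remark}
Let $u_0$ be the linear interpolation of a two-sided random walk whose
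steps are centered and have variance $v^2\in(0,\infty)$. Then the
hypothesis holds with $X=vB$, where $B$ is a standard Brownian motion.
Indeed, Donsker's theorem gives convergence on compact sets, and
Kolmogorov's maximal inequality on dyadic intervals controls the weighted
norm at infinity. In particular, one may choose $\e^{2\pi\mathrm iu_0(j)}$
independent and uniform on the circle for $j\in\Z$, and interpolate along
shortest arcs. By (\ref{eq:scaling}), the variance only affects the units:
$h^{vB}(s,x)$ has the law of $v^2h^B(s,x/v^2)$.
\end{remark}

We finally turn to the interval model (\ref{eq:model}). Let $\chi_0$ be a
stationary process with values $\pm1$ and locally finitely many jumps,
and assume that $X_0(x)=\int_0^x\chi_0$ lies in $\cX$ almost surely. We
define the evolution of this partition, for $s\ge1$, by $h=h^{X_0}$. The
calculation made for cups shows that any classical solution of
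(\ref{eq:model}) with height $o(|x|)$, extended by $X_0$ for $s\le1$,
solves (\ref{eq:sand}). By Theorem~\ref{thm:cauchy} it coincides with
$h$.

Conversely, each $h(s)$ is a zigzag with locally finitely many corners.
To see this, approximate $X_0$ in $\cX$ by cups with initial time $1$
which agree with $X_0$ on larger and larger intervals. By
Lemma~\ref{lem:facet}, their corners move with speed at most $C(1+|x|)$
for $s\le S$. Hence the number of corners in a bounded set is bounded
uniformly along the approximation, and the claim follows in the limit.

\begin{theorem}\label{thm:model}
Assume that $\lambda^{-H}X_0(\lambda\,\cdot)\to X$ in law in $\cX$, where
$X$ satisfies {\rm(H)}. Then the length $L(s,0)$ of the interval of
{\rm(\ref{eq:model})} containing the origin satisfies
\[
  s^{-\gamma}L(s,0)\ \longrightarrow\ L^*\qquad\text{in law, as }s\to\infty,
\]
where $L^*$ is as in Theorem~\ref{thm:self}. Moreover, the two-phase
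pattern $s\,(\pl_xh)(s,s^\gamma\,\cdot)$ converges in law to
$\pl_xh^X(1,\cdot)$ in $L^1_\loc(\R)$.
\end{theorem}

\begin{proof}
Let $h_\nu(s,x)=\nu^{1-\gamma}h(\nu s,\nu^\gamma x)$, and denote by
$L_\nu$ and $L_\infty$ the facet lengths of $h_\nu$ and $h^X$. Along a
sequence $\nu\to\infty$ we may assume, as before, that the data converge
almost surely. Then $h_\nu\to h^X$ locally uniformly. The slopes
$\pl_xh_\nu(1,\cdot)$ are bounded by one and converge weakly to a
function of modulus one, so they converge in $L^1_\loc$.

By stationarity, $G_\nu(s)=\E\,(1+L_\nu(s,x))^{-1}$ does not depend on
$x$. We use (\ref{eq:mono}) with $\mu=1$ and
$\psi(x)=R^{-1}(1-|x|/R)_+$. Averaging over $s_1\in(1-\eps,1)$, taking
expectations and letting $R\to\infty$, we get
\[
  G_\nu(1)\le\frac1\eps\int_{1-\eps}^1G_\nu(s)\dd s .
\]
By Lemma~\ref{lem:compact}~b), the right-hand side converges to the same
average of $G_\infty(s)=\E\,(1+s^\gamma L^*)^{-1}$. This function is
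continuous, so $\limsup G_\nu(1)\le G_\infty(1)$. On the other hand,
Lemma~\ref{lem:compact}~a) gives
$\liminf(1+L_\nu(1,x))^{-1}\ge(1+L_\infty(1,x))^{-1}$ almost everywhere.
These two facts imply that $L_\nu(1,\cdot)\to L_\infty(1,\cdot)$ in
measure, for the product of $\bbP$ with Lebesgue measure on $[0,1]$. By
stationarity, $L_\nu(1,0)=\nu^{-\gamma}L(\nu,0)$ converges in law to
$L^*$.
\end{proof}

\begin{remark}
Theorem~\ref{thm:model} applies, with $\gamma=2$, to any stationary
renewal process whose intervals have finite nonzero variance and carry
alternating signs. Some disorder is necessary, since a partition into
equal intervals is an equilibrium of (\ref{eq:model}).
\end{remark}

\appendix
\section{Construction of the supersolutions}\label{app:A}

We use the following elementary asymptotics. If $P$ is a positive
function on $[-1/2,1/2]$ with $|P'|\le CP$, then, as $E=P(0)\to0$,
\begin{equation}\label{eq:int}
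  \int_{-1/2}^{1/2}\frac{\d u}{\sqrt{2W+2P}}=\log\frac1E+\cO(1),\qquad
  \int_{-1/2}^{1/2}\frac{P\dd u}{(2W+2P)^{3/2}}=1+o(1).
\end{equation}
Both follow from $2W(u)=u^2+\cO(u^3)$ by setting $u=\sqrt E\,z$.
Similarly, for small $\delta>0$ we have $W>W(\delta)$ on $(\delta,1/2]$,
and
\begin{equation}\label{eq:foot}
  \int_\delta^{1/2}\frac{\d u}{\sqrt{2W(u)-2W(\delta)}}
  =\log\frac1\delta+\cO(1).
\end{equation}

Our barriers are obtained by prescribing
$P=\frac12|\pl_xU|^2-W(U)$ as a function of $t$ and of the value of $U$.
Let $P(t,u)$ be defined for $u\ge\delta$ and equal to $-W(\delta)$ near
$u=\delta$, and assume that $p=\sqrt{2W+2P}>0$ for $u>\delta$. Let
$\xi(t,u)$ satisfy $\pl_u\xi=1/p$. We define $U(t,\cdot)$ as the inverse
of $\xi(t,\cdot)$, extended by the constant $\delta$ to the left. Then
$U$ is $C^1$ and $\pl_xU$ is locally Lipschitz. The constant part is a
supersolution because $W'(\delta)>0$. On the increasing part,
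$\pl_tU=-p\,\pl_t\xi$ and $\pl_x^2U-W'(U)=\pl_uP$. Hence $U$ is a
supersolution provided that
\begin{equation}\label{eq:super}
  \pl_t\xi\le-\frac{\pl_uP}p .
\end{equation}
For a small fixed $\eps>0$, we introduce the periodic functions
$\rho_-=(\sqrt{2W}-\eps)_+$ and $\rho_+=\sqrt{2W}+\eps$. The function
$\rho_-$ vanishes near the integers and is positive at $1/2$. Moreover,
\begin{equation}\label{eq:rho}
  \rho_-\le p\le\rho_+\qquad\text{whenever }|P|\le\eps^2/2 .
\end{equation}

\smallskip\noindent{\bf Proof of Lemma~\ref{lem:cone}.}
We may take $x=0$. Choose $\theta'\in(\theta,1)$, and set
$E=\delta=T^{-1/\theta'}$ and
\[
  P(u)=-W(\delta)+E\int_0^{\min\{u,1\}}\rho_-(w)\dd w,\qquad
  \xi(t,u)=1-Et+\int_\delta^u\frac{\d w}{p(w)} .
\]
For large $T$, the function $P$ is comparable to $E$ on $[1/2,\infty)$,
and (\ref{eq:super}) follows from (\ref{eq:rho}). Since $ET<1$, the
function $U(t,\cdot)$ is constant near the origin for $t\le T$. Thus
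$U(t,|y|)$ is a supersolution on $[0,T]\times\R$.

By (\ref{eq:int}) and (\ref{eq:foot}), we have
$\xi(t,j+1/2)\le(j+1)(\log T)/\theta$ for all integers $j\ge0$, if $T$ is
large. Therefore $U(t,|y|)\ge\theta|y|/\log T-2$. Let $c$ be the supremum
in the statement. Then $u(t,y)\le\lceil c\rceil+2+U(t,|y|)$ at time
$t_1$, hence up to time $T$. Since $U(t,0)=\delta$, the result follows.
\QED

\noindent{\bf Proof of Lemma~\ref{lem:ramp}.}
We subtract the integer $\lfloor ay_-\rfloor$, and set
$\delta=\e^{-s_2\ell}$, $N=ay_+-\lfloor ay_-\rfloor$ and
$u_c=ay_c-\lfloor ay_-\rfloor$. By assumption, $u_c/N$ tends to a limit
$\theta_c\in(1/2,1)$. We fix $\theta_*\in(1/2,\theta_c)$, set
$u_*=\theta_*N$, and choose $\eps$ so small that
\begin{equation}\label{eq:eps}
  \theta_*^2\int_0^1\rho_->(1-\theta_*)^2\int_0^1\rho_+ .
\end{equation}
Define $q$ on $[0,N]$ by $q(0)=0$ and
\[
  q'(u)=\begin{cases}(u_*-u)\rho_-(u)&\text{if }u\le u_*,\\
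  (u_*-u)\rho_+(u)&\text{if }u\ge u_*.\end{cases}
\]
This function increases up to $u_*$ and decreases afterwards. We have
$q(1/2)\ge cN$, and $q(N)\ge cN^2$ by (\ref{eq:eps}). Hence
$cN\le q\le CN^2$ and $|q'|\le Cq$ on $[1/2,N]$. For
$\e^{s_1\ell}\le t\le\e^{s_2\ell}$ we take
\[
  P(t,u)=\frac{q(u)}t-W(\delta),\qquad
  \xi(t,u)=a\ell x_c+\int_{u_c}^u\frac{\d w}{p(t,w)} .
\]
Since $W(\delta)=\cO(t^{-2})$ and $\log N=o(\ell)$, we have
$P=(1+o(1))q/t$ and $\log(1/P)=\log t+o(\ell)$ uniformly on $[1/2,N]$. We
apply (\ref{eq:int}) to each period, and (\ref{eq:foot}) to
$[\delta,1/2]$, recalling that $q$ vanishes near $0$. Uniformly for
$u\in[\delta,N]$, this gives
\begin{align*}
  \xi(t,u)&=a\ell x_c+(u-u_c)\log t+o(a\ell),\\
  t\,\pl_t\xi(t,u)&=\int_{u_c}^u\frac{q(w)}{t\,p(t,w)^3}\dd w=u-u_c+o(N).
\end{align*}
The first formula yields the announced limits. By the second,
$t\pl_t\xi\le u-u_*$ for large $\ell$. On the other hand, (\ref{eq:rho})
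gives $-t\,\pl_uP/p=-q'/p\ge u-u_*$ on both sides of $u_*$. Thus
(\ref{eq:super}) holds. \QED

\section{Bounds on the gradient}\label{app:B}

We first treat a monotone front, and then deduce Lemma~\ref{lem:grad} by
comparing slopes.

\begin{lemma}\label{lem:modica}
Let $N\ge1$ be an integer and $K>0$. Let $V$ solve {\rm(\ref{eq:AC})} with
$V(0,x)=\max\{-N,\min\{Kx,N\}\}$. Then
$\frac12|\pl_xV|^2-W(V)\le CN^3/t$ for all $t>0$, where $C$ depends only
on $W$.
\end{lemma}

\begin{proof}
The function $P=\frac12V_x^2-W(V)$ satisfies
\begin{equation}\label{eq:P}
  P_x=V_xV_t,\qquad P_t=P_{xx}-V_t^2-2W'(V)V_t .
\end{equation}
Let $E=AN^3/t$, with $A$ to be chosen. For $|u|\le N$ we define
\[
  p=\sqrt{2W(u)+2E},\qquad n=\int_0^u\frac E{p^3}\dd w,\qquad
  g=-\frac2t\int_0^up\,n\dd w,\qquad Q=E+g .
\]
For all $E>0$ we have $\int_0^1Ep^{-3}\dd w\le C\min\{1,E^{-1/2}\}$, so
that $|n|+|pn|\le CN$. We also have $|W'|\le Cp$, $|tp_t|\le p$ and
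$|tn_t|\le C|n|$. It follows that
\[
  |g|+t|g_t|\le CN^2/t,\qquad|g_{uu}|\le CN/t,
\]
with $C$ independent of $A$. Since $p^2g_{uu}-W'g_u=-2E/t$, we can fix
$A$ so large that $E/2\le Q\le2E$ and
\begin{equation}\label{eq:Q}
  Q_t-(2W+2Q)Q_{uu}+W'Q_u=\frac Et+g_t-2g\,g_{uu}>0 .
\end{equation}

We claim that $P<Q(t,V)$. This is true for small $t$, because $V_x$ is
bounded. It is also true for large $|x|$, locally uniformly in $t$,
because $P\to0$ at infinity. If the claim fails, there is a first point
of contact. At that point $V_x^2=2W+2Q>0$, and $P_x=Q_uV_x$ gives
$V_t=Q_u$. Moreover,
\[
  P_t\ge Q_t+Q_u^2,\qquad P_{xx}\le(2W+2Q)Q_{uu}+Q_u(Q_u+W').
\]
Inserting these relations into (\ref{eq:P}), we obtain
$Q_t\le(2W+2Q)Q_{uu}-W'Q_u-Q_u^2$, which contradicts (\ref{eq:Q}).
\end{proof}

\noindent{\bf Proof of Lemma~\ref{lem:grad}.}
Let $X$ be the limit of the data. Since $X_1^\pm=o(|x|)$, we can choose
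$R'$ such that $M=1+\max_{|x|\le R'}|X_1^\pm(x)|$ satisfies $R'>R+8M$. Let
$J=[-R'a\ell,R'a\ell]$. By Lemma~\ref{lem:cone}, $|u|\le aM$ on
$[0,\e^\ell]\times J$ for large $\ell$.

Set $N=\lceil aM\rceil+5$, and choose $K\ge N$ larger than
$\max_J|\pl_xu(1,\cdot)|$. Let $V$ be the front of
Lemma~\ref{lem:modica}, started at time $1$. By Lemma~\ref{lem:cone},
\begin{equation}\label{eq:front}
  \pm V(t,x)\ge N-4\qquad\text{for }\pm x\ge4N\ell+1,\quad1\le t\le\e^\ell .
\end{equation}
Given $x_1$ with $|x_1|\le Ra\ell$, we can thus find $z$ with
$|z-x_1|\le4N\ell+1$ such that $w(t,x)=V(t,x-z)-u(t,x)$ vanishes at
$(\e^\ell,x_1)$.

The function $w$ solves a linear equation $w_t=w_{xx}+c(t,x)w$ with
bounded $c$. By (\ref{eq:front}) and the choice of $R'$, it is negative
at the left end of $J$ and positive at the right end, for
$1\le t\le\e^\ell$. By the choice of $K$, it changes sign exactly once in
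$J$ at time $1$. For such an equation with nonvanishing boundary values,
the number of sign changes does not increase with time (Sturm's theorem,
see \cite{An88}). Hence $w_x(\e^\ell,x_1)\ge0$, since otherwise there
would be at least three sign changes.

By Lemma~\ref{lem:modica}, we conclude that
$\pl_xu\le(2W(u)+CN^3\e^{-\ell})^{1/2}$ at $(\e^\ell,x_1)$. Reflecting $x$
gives the same bound for $-\pl_xu$. Since $\log N=o(\ell)$, the lemma
follows. \QED

\begin{thebibliography}{MNP10}

\bibitem[ABM11]{ABM11}
\textsc{N. Alibaud, A. Briani, R. Monneau:} Diffusion as a singular
homogenization of the Frenkel-Kontorova model. \textit{J. Differential
Equations} \textbf{251} (2011) 785--815.

\bibitem[An88]{An88}
\textsc{S. Angenent:} The zero set of a solution of a parabolic equation.
\textit{J. Reine Angew. Math.} \textbf{390} (1988) 79--96.

\bibitem[BaS91]{BaS91}
\textsc{G. Barles, P.E. Souganidis:} Convergence of approximation schemes
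for fully nonlinear second order equations. \textit{Asymptotic Anal.}
\textbf{4} (1991) 271--283.

\bibitem[BOS11]{BOS11}
\textsc{F. Bethuel, G. Orlandi, D. Smets:} Slow motion for gradient
systems with equal depth multiple-well potentials. \textit{J. Differential
Equations} \textbf{250} (2011) 53--94.

\bibitem[BrL91]{BrL91}
\textsc{M. Bramson, J.L. Lebowitz:} Asymptotic behavior of densities for
two-particle annihilating random walks. \textit{J. Stat. Phys.}
\textbf{62} (1991) 297--372.

\bibitem[BDG94]{BDG94}
\textsc{A. Bray, B. Derrida, C. Godr\`eche:} Non-trivial algebraic decay
in a soluble model of coarsening. \textit{Europhys. Lett.} \textbf{27}
(1994) 175--180.

\bibitem[CaP89]{CaP89}
\textsc{J. Carr, R.L. Pego:} Metastable patterns in solutions of
$u_t=\eps^2u_{xx}-f(u)$. \textit{Comm. Pure Appl. Math.} \textbf{42}
(1989) 523--576.

\bibitem[Ch04]{Ch04}
\textsc{X. Chen:} Generation, propagation, and annihilation of metastable
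patterns. \textit{J. Differential Equations} \textbf{206} (2004) 399--437.

\bibitem[EcR98]{EcR98}
\textsc{J.-P. Eckmann, J. Rougemont:} Coarsening by Ginzburg-Landau
dynamics. \textit{Comm. Math. Phys.} \textbf{199} (1998) 441--470.

\bibitem[EFG97]{EFG97}
\textsc{L.C. Evans, M. Feldman, R.F. Gariepy:} Fast/slow diffusion and
collapsing sandpiles. \textit{J. Differential Equations} \textbf{137}
(1997) 166--209.

\bibitem[FRT14]{FRT14}
\textsc{A. Faggionato, C. Roberto, C. Toninelli:} Universality for
one-dimensional hierarchical coalescence processes with double and triple
merges. \textit{Ann. Appl. Probab.} \textbf{24} (2014) 476--525.

\bibitem[GaM03]{GaM03}
\textsc{Th. Gallay, A. Mielke:} Convergence results for a coarsening
model using global linearization. \textit{J. Nonlinear Sci.} \textbf{13}
(2003) 311--346.

\bibitem[HNV16]{HNV16}
\textsc{M. Helmers, B. Niethammer, J.J.L. Vel\'azquez:} Mathematical
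analysis of a coarsening model with local interactions. \textit{J.
Nonlinear Sci.} \textbf{26} (2016) 1227--1291.

\bibitem[Je97]{Je97}
\textsc{R.L. Jerrard:} Singular limits of scalar Ginzburg-Landau
equations with multiple-well potentials. \textit{Adv. Differential
Equations} \textbf{2} (1997) 1--38.

\bibitem[LaP17]{LaP17}
\textsc{E. Lazar, R. Pemantle:} Coarsening in one dimension: invariant
and asymptotic states. \textit{Israel J. Math.} \textbf{221} (2017)
59--84.

\bibitem[MNP10]{MNP10}
\textsc{G. Menon, B. Niethammer, R.L. Pego:} Dynamics and self-similarity
in min-driven clustering. \textit{Trans. Amer. Math. Soc.} \textbf{362}
(2010) 6591--6618.

\bibitem[Mo85]{Mo85}
\textsc{L. Modica:} A gradient bound and a Liouville theorem for
nonlinear Poisson equations. \textit{Comm. Pure Appl. Math.} \textbf{38}
(1985) 679--684.

\bibitem[NaK86]{NaK86}
\textsc{T. Nagai, K. Kawasaki:} Statistical dynamics of interacting
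kinks II. \textit{Physica A} \textbf{134} (1986) 483--521.

\bibitem[Pr96]{Pr96}
\textsc{L. Prigozhin:} Variational model of sandpile growth.
\textit{European J. Appl. Math.} \textbf{7} (1996) 225--235.

\bibitem[RuB95]{RuB95}
\textsc{A. Rutenberg, A. Bray:} Unwinding scaling violations in phase
ordering. \textit{Phys. Rev. Lett.} \textbf{74} (1995) 3836--3839.

\bibitem[ToW83]{ToW83}
\textsc{D. Toussaint, F. Wilczek:} Particle-antiparticle annihilation in
diffusive motion. \textit{J. Chem. Phys.} \textbf{78} (1983) 2642--2647.

\end{thebibliography}
\end{document}
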